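\documentclass[11pt]{article}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\usepackage[compact]{titlesec}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{property}{Property}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\qtop}{\mathtt{top}}
\newcommand{\qright}{\mathtt{right}}
\newcommand{\repl}{\mathtt{replace}}
\newcommand{\head}[1]{\par\smallskip\noindent{\bf #1}\ }

\begin{document}
\title{Dynamic Convex Hulls and Stabbing-Max\\ with $\log^{o(1)} n$ Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the update time of dynamic geometric searching on the word RAM, for coordinates of $O(\log n)$ bits. We show that a planar convex hull can be maintained under insertions and deletions in $2^{O(\sqrt{\log\log n})}$ expected amortized time, with extreme point queries in $\log^{1+o(1)}n$ time. This update time is $o(\log^{\eps}n)$ for every $\eps>0$; the best published bound is $O(\log n)$.

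For prefix maximum and dominance emptiness queries we obtain the optimal query time $O(\log n/\log\log n)$ with $(\log\log n)^{O(1)}$ amortized update time. For the stabbing-max problem we obtain the same query time with $O(\log^{\eps}n)$ update time, or $O(\log n)$ query time with $(\log\log n)^{O(1)}$ update time. These structures are deterministic. The previous update time for all three problems was $O(\log^{1/2+\eps}n)$.
\end{abstract}

\section{Introduction}
Several basic data structure problems ask which member of a changing set of functions is largest at a query value. In the \emph{stabbing-max} problem we store intervals with priorities and look for the interval of highest priority that contains a given point. If all intervals are unbounded on the same side, this is the \emph{prefix maximum} problem; it includes testing whether a quadrant contains a point of a planar set (\emph{dominance emptiness}). If the functions are linear, we obtain the \emph{dynamic convex hull} problem: maintain a planar point set and find its extreme point in a given direction.

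The query time of these problems is understood. With poly-logarithmic updates it is $\Theta(\log n/\log\log n)$ on the word RAM~\cite{AHR98,DP07,N10}. Much less is known about the update time, and that is the subject of this paper.

\head{Previous and Related Work.}
Following Kaplan, Molad, and Tarjan~\cite{KMT03}, Agarwal, Arge, and Yi~\cite{AAY05} solved the stabbing-max problem with $O(\log n)$ time per operation. Nekrich~\cite{N10} reached the optimal query time by searching in dynamic catalogs on a tree, and later~\cite{N11} combined it with $O(\log n)$ update time and linear space. Wilkinson~\cite{W14} achieved $O(\log^{1/2+\eps}n)$ update time and optimal query time for dominance queries. Chan and Tsakalidis obtained these bounds for three-sided queries~\cite{CT18a}, and for stabbing-max and horizontal point location~\cite{CT18b}. The exponent $1/2$ comes from packing about $\sqrt{\log n}$ updates into a machine word.

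For convex hulls, Overmars and van Leeuwen~\cite{OL81} gave a structure with $O(\log^2 n)$ update time and $O(\log n)$ query time. Chan~\cite{C01} lowered the amortized update time to $O(\log^{1+\eps}n)$, and Brodal and Jacob~\cite{BJ02} to $O(\log n)$, which is optimal for algebraic computation trees. On the word RAM, Demaine and P\u{a}tra\c{s}cu~\cite{DP07} made the queries faster. We know of no published structure with $o(\log n)$ update time and poly-logarithmic query time.

\head{Our Results.}
Below, query times are worst-case and update times are amortized.\\
1. A planar convex hull can be maintained in $2^{O(\sqrt{\log\log n})}$ expected time per update, with extreme point queries in $2^{O(\sqrt{\log\log n})}\log n$ time (Theorem~\ref{th:hull}).\\
2. Prefix maximum and dominance emptiness queries can be answered in $O(\log n/\log\log n)$ time, with $(\log\log n)^{O(1)}$ time per update (Theorem~\ref{th:prefix}).

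The query time is optimal in the second result, but not in the first.

\head{Applications.}
The second result yields a stabbing-max structure with optimal query time and $O(\log^{\eps}n)$ update time, and another with $O(\log n)$ query time and $(\log\log n)^{O(1)}$ update time (Theorem~\ref{th:stab}). The same bounds hold for finding the largest element in the catalogs on a node-to-root path. Our method does not extend to three-sided queries or horizontal point location.

We use a word RAM with $\Theta(\log n)$-bit words, where $n$ is a sufficiently large upper bound on the number of stored objects. Coordinates, priorities, and query vectors are integers bounded by a fixed polynomial in $n$. Look-up tables are precomputed in $o(n)$ time. We write $\ell=\lceil\log\log n\rceil$, and $\eps>0$ is an arbitrary constant. A \emph{dictionary} is the deterministic linear space structure of Andersson and Thorup~\cite{AT07}; on such keys it supports updates and predecessor queries in $O(\ell^2)$ time.

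\section{Main Idea}
Divide the points into vertical columns. The usual recursion stores each column in one structure and a summary of the columns in another. An update may affect both, and this costs $\Theta(\log n)$ in total. In our structures an update enters only \emph{one} recursive substructure, as in a van Emde Boas tree, while a query enters two.

A new point that can matter only to queries answered in its own column goes to that column. Any other point goes to a common \emph{pool}, which is polynomially smaller than the whole set. Keeping the extreme points apart in this way is familiar from priority search trees~\cite{M85} and priority R-trees~\cite{ABHY08}.

The difficulty is that points change roles. The pool fills up, and deletions expose points of the columns. Moving all these points by recursive updates would bring back the branching. However, they move in large batches, and each batch is cut off by a line from the points that stay. For convex hulls we store these batches in deletion-only structures. Since separated sets alternate only a few times along the hull, we can search all batches together without merging them after each change. For prefix maxima the separating lines are horizontal. There it suffices to exchange the axes inside each column, so that a batch consists of a few whole columns of the next level.

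\section{Dynamic Convex Hull}
\head{Overview.}
We first describe three auxiliary structures and then the recursion. In this section $\tO(\cdot)$ hides a factor $2^{O(\sqrt{\ell})}$, and $h=2^{\lceil\sqrt{\ell}\rceil}$. An \emph{OL-tree} is the structure of~\cite{OL81}. On $z$ points it supports updates in $O(\log^2 z)$ time, and finds an extreme vertex or the neighbors of a vertex in $O(\log z)$ time.

By symmetry it suffices to maximize $y+sx$ for a given \emph{direction} $s$; the leftmost and rightmost points are found with a dictionary. A point $p$ \emph{beats} $q$ at $s$ if this value is strictly larger for $p$. At $s=\pm\infty$ we compare $\pm x$. The direction of a non-vertical line is the $s$ at which its points tie. ``Above'' always means strictly above. We avoid ties in searches by increasing $s$ by a sufficiently small $1/n^{O(1)}$.

The whole structure will be rebuilt before it has received $4n$ insertions. As in~\cite{ECS97}, fix a prime $\pi\in(4n,8n)$ and replace the $i$-th inserted point $(x,y)$ by $(Ux+i,\,Uy+(i^2\bmod \pi))$, where $U=n^{O(1)}$ is a large multiple of $\pi$. Modulo $\pi$ the new points lie on a parabola, so their $x$-coordinates are distinct and no three are collinear. An extreme perturbed point is also extreme in the original set.

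\head{Range Searching.}
We use the following result of Chan and P\u{a}tra\c{s}cu~\cite{CP10}: a batch of $z$ points can be located in a planar subdivision of size $O(z)$, with rational coordinates of $O(\log n)$ bits, in $z\,2^{O(\sqrt{\log\log z})}$ expected time.

\begin{lemma}\label{lem:range}
There is a constant $0<\delta<1$ such that a set of at most $z$ points can be maintained in $\tO(1)$ expected amortized time per update, so that the $\kappa$ points above a query line can be counted in $O(z^{1-\delta})$ time and reported in $O(z^{1-\delta}+\kappa)$ time.
\end{lemma}
\begin{proof}
First consider $m$ points subject to deletions only. Let $g=4^i=\Theta(m^{\eta})$ for a small constant $\eta$, and apply Willard's partition~\cite{W82} to a random sample of $g^3$ points. That is, cut the sample by two lines, each through two sample points, into four open wedges with at most a quarter of the sample each, and recurse to depth $i$. This gives $g$ convex cells, of which any line meets at most $3^i$. A cell is an intersection of $2i$ halfplanes, so by~\cite{VC71} with constant probability every cell contains $O(m/g)$ points. We distribute the points to the cells in $\tO(m)$ time using~\cite{CP10}, and repeat if a cell is too large. The $O(g)$ points on the cutting lines are kept apart.

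Each cell keeps a list and a counter. A query classifies all cells and scans those that the line meets, in time $g^{O(1)}+O((3/4)^im)=m^{1-\Omega(1)}$.

To support insertions, build this structure on every group of $\lceil\sqrt z\rceil$ consecutive insertions, and regroup all points after every $z$ insertions. A query visits $O(\sqrt z)$ groups and scans the unfinished one.
\end{proof}

\head{Deletion-Only Data Structure.}
Our next tool uses the conflict lists of Clarkson and Shor~\cite{CS89} and a hierarchy of samples similar to Chan's~\cite{C00}. Fix two \emph{sentinels}, one to the left and one to the right of all possible points. We place them so low that general position is preserved and every point beats them at every query direction. For a sample $R$, let $H(R)$ be the upper hull of the sentinels and the undeleted points of $R$. The \emph{list} of an edge consists of the undeleted points above its line. Its \emph{size} is the length of this list when the edge first appears. Under deletions, an edge is destroyed only when one of its endpoints is deleted.

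\begin{property}\label{prop:cover}
If $v$ is a vertex of $H(R)$ that is extreme at $s$, and $q$ beats $v$ at $s$, then $q$ is in the list of an edge incident to $v$.
\end{property}
Indeed, $s$ lies between the directions of the two edges at $v$, and the difference between the values of $q$ and $v$ is linear in $s$. If $v$ is a sentinel, this difference grows as $s$ moves towards the direction of its only edge.

\begin{property}\label{prop:sample}
Let each point belong to $R$ independently with probability $1/k$, and let $D$ points be deleted in a fixed order. The expected number of destroyed edges is at most $2D/k$, and their expected total size is at most $6D$. With high probability every edge has size $O(k\log n)$.
\end{property}
\begin{proof}
Deleting $p$ destroys at most two edges, and only if $p\in R$. Condition on $p\in R$. Order the undeleted points to the right of $p$ by decreasing slope from $p$, and let $X$ be the number of them that precede the first sample point or sentinel. Define $X'$ symmetrically on the left. Both have expectation at most $k$. By concavity, the current list of either edge at $p$ has at most $X+X'$ points.

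Now condition on the random choices for all undeleted points; they determine the edges at $p$. For such an edge $e$, go through the previously deleted points above its line in reverse order of deletion. The edge appeared when the first sample point in this order was deleted, or at the start if there is none. So the size of $e$ exceeds the length of its current list by at most $k$ in expectation. The contribution of $p$ is therefore at most $2\cdot 3k/k=6$.

Finally, a fixed pair with $bk\ln n$ points above its line at a fixed time is an edge at that time with probability at most $n^{-b}$. There are $n^{O(1)}$ pairs and times.
\end{proof}
The failure probability can be made smaller than any inverse polynomial, so it does not affect expected running times.

\begin{lemma}\label{lem:del}
There is a constant $a\ge2$ and a structure for $z$ points whose construction and deletions take $\tO(z)$ expected time in total. It finds an extreme point in $O(\log z)$ time. Given a line with no sentinel above it, it reports the $\kappa$ points above the line in $O(\log^a n+\ell\kappa)$ expected time. The deletions and the lines must be independent of its random choices.
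\end{lemma}
\begin{proof}
Let $k_0=z$ and $k_{i+1}=k_i^{1-\delta/2}$, stopping at the first $m$ with $k_m\le\log^{4/\delta}n$. Then $m=O(\ell)$, and for $i<m$ both $\log^2n$ and $(k_i\log n)^{1-\delta}$ are at most $k_{i+1}$. Take nested samples $\emptyset=R_0\subseteq R_1\subseteq\dots\subseteq R_m$, where $R_i$ has rate $1/k_i$ for $i\geq 1$. Keep each $H(R_i)$ in an OL-tree, and the list of each edge in the structure of Lemma~\ref{lem:range}. The lists on level $m$, which have poly-logarithmic size, are also kept in OL-trees. Each point has pointers to its copies.

We process a deletion in order of increasing $i$. No point of $R_i$ lies above a new edge of $H(R_{i+1})$. By Property~\ref{prop:cover}, its list is obtained by querying two lists on level $i$, in time $O(k_{i+1})$ plus its size. To bound the total cost, suppose that all points are eventually deleted. By Property~\ref{prop:sample}, level $i$ then has $O(z/k_i)$ edges of total size $O(z)$ in expectation; the one edge that is never destroyed has size at most $z$. Hence each level costs $\tO(z)$.

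By Property~\ref{prop:cover}, the extreme point is the extreme vertex of $H(R_m)$ or lies in one of two lists on level $m$. To report the points above a line, find the largest $i$ such that $H(R_i)$ has no vertex above it, and query two lists on level $i$. If $i=m$, this takes poly-logarithmic time. A given $i<m$ costs $O(k_{i+1}+\kappa)$ and occurs with probability at most $\kappa/k_{i+1}$.
\end{proof}

\head{Separated Clumps.}
A \emph{clump} is a set of points, possibly equipped with a \emph{base line} such that all its points are above this line. A family of clumps is \emph{separated} if for any two nonempty clumps, either a vertical line separates them, or one of them has a base line with no point of the other above it.

\begin{lemma}\label{lem:clumps}
Let $j\ge\log^a n$. A separated family with at most $M$ points can be maintained under additions of clumps and deletions of points, with extreme point queries in $O(h\log M)$ time. If $t\le j^{O(h)}$ clumps with $z$ points in total are added, the expected total update time is $\tO(z+tj^4)$.
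\end{lemma}
\begin{proof}
We apply the logarithmic method with a large base, as in~\cite{BS80,C01}. \emph{Tier} $i$ consists of fewer than $j$ \emph{blocks}. A block is a union of $j^i$ clumps, stored by Lemma~\ref{lem:del}. When a tier has $j$ blocks, they are merged into a block of the next tier. There are $O(h)$ tiers, so all blocks cost $\tO(z+t)$. It remains to search a tier without visiting all of its blocks.

Sample each point with probability $1/k$, $k=j^2$, when it is added. Each tier keeps the hull $H(R)$ of its sample points in an OL-tree, and a sorted list of the directions of its base lines. Regard each sentinel as a clump. An edge of $H(R)$ is a \emph{gate} if its endpoints belong to different clumps, or if one of its endpoints is extreme at the direction of a base line. The gates are kept in a balanced search tree. When an edge becomes a gate, we obtain its list by querying every block of the tier, and store this list by Lemma~\ref{lem:del}. After a sample point is deleted, new gates can appear only at endpoints of new edges; we test each such endpoint by binary search among the base directions. The hull and the gates are rebuilt whenever the tier receives a block.

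There are $O(t')$ gates at any time in a tier with $t'$ clumps. Indeed, two clumps $A,B$ cannot occur along $H(R)$ in the order $A,B,A,B$, since their convex hulls are disjoint. A sequence on $t'+2$ symbols without this pattern has $O(t')$ runs. Each base line contributes $O(1)$ further gates.

For a query $s$, let $v$ be the extreme vertex of $H(R)$. If $v$ is a sentinel, then $H(R)$ is a single gate whose list holds all points. Otherwise let $e,e'$ be the nearest gates to the left and right of $v$, with directions $\sigma\le s\le\sigma'$. The set $V$ of vertices between them lies in one clump $A$. We claim that the extreme point $q$ of the tier is in $A$ or in the list of $e$ or $e'$. Three queries to structures of Lemma~\ref{lem:del} then find $q$.

Suppose $q\notin A$, so that $q$ beats all of $V$ at $s$. If $V=\{v\}$, apply Property~\ref{prop:cover}. Otherwise no base direction lies in $[\sigma,\sigma']$, since no edge between vertices of $V$ is a gate. By separation there is a direction $\tau$, either a base direction or $\pm\infty$, at which $q$ beats all of $V$ or is beaten by all of $V$. By symmetry assume $\tau<\sigma$. By linearity, in the first case $q$ beats all of $V$ at $\sigma$, and in the second case it beats all of $V$ at $\sigma'$. Both gates have an endpoint in $V$, so the claim follows.

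Consider the period between two rebuildings of a tier with $t'$ clumps and $z'$ points, during which $D$ points are deleted. A gate remains a gate until it is destroyed. By Property~\ref{prop:sample}, the period creates $O(t'+D/k)$ gates of total size $O(t'k\log n+D)$ in expectation. Apart from the output, querying the blocks costs $O(j\log^an)=O(k)$ per gate. So the period costs
\[
\tO\bigl(D+t'k\log n+(z'/k)\log^2n\bigr).
\]
A clump stays in a tier for at most $j$ periods. Summing over periods and tiers proves the lemma.
\end{proof}

\head{Recursive Data Structure.}
A \emph{node} of capacity $M=2^{\mu}$ starts empty and receives at most $M$ insertions during its life. It is allocated at its first insertion. If $\mu\le ah\ell$, the node is an OL-tree, with $\tO(1)$ update time. Otherwise let
\[
j=2^{\lceil\mu/h\rceil},\qquad c=j^{C},\qquad K=c/j^2,\qquad\text{where } C=\max(6,\lceil3/\delta\rceil).
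\]
Then $j\ge\log^an$, $K\ge j^4$, and $K\ge c^{1-\delta}\log^2n$.

The plane is divided into vertical \emph{columns}, initially one. Every point of the node is stored in exactly one of three places:
\begin{itemize}\setlength{\itemsep}{0pt}
\item the \emph{pool}, a node of capacity $M/j$;
\item the \emph{child} of its column, a node of capacity $c$;
\item a clump. All clumps of the node are kept in one structure of Lemma~\ref{lem:clumps}.
\end{itemize}
Dictionaries record the column boundaries and the place of each point.

Time is divided into \emph{epochs}. Each column has a \emph{ceiling}, which is $+\infty$ at the start of an epoch. Its points that are not above the ceiling form its \emph{core}. The core will have at most $2c$ points, and we keep a copy of it in the structure of Lemma~\ref{lem:range}.

To \emph{cut} a column by a line $\lambda$, we report its core points above $\lambda$ and delete them from the child or from their clumps. We then add them as a new clump with base line $\lambda$, and replace the ceiling by its pointwise minimum with $\lambda$. We allow $\lambda=-\infty$; this takes the whole core and gives a clump without a base line. The breakpoints of the ceiling, rounded to integers, are kept in a dictionary. Thus a point is compared with the ceiling in $O(\ell^2)$ time, and a line is added to it in $O(\log^2 n)$ amortized time.

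At the start of an epoch we build a balanced binary tree over the columns and compute a \emph{certificate} for each of its inner vertices $u$. This is a thick version of the bridge in an OL-tree. Let $u$ have $r_u$ columns below it, and put $\kappa=Kr_u$. If one side of $u$ has fewer than $\kappa$ core points, we cut all columns on that side by $-\infty$, and the certificate points to the other side until the epoch ends. Otherwise we find a line $\lambda_u$ that has exactly $\kappa$ core points of each side above it, and cut all $r_u$ columns by $\lambda_u$. These $2\kappa$ points are the \emph{witnesses} of $u$.

To find $\lambda_u$, consider the $2\kappa$ best core points below $u$ at direction $s$. The number of them on the right side is nondecreasing in $s$ and changes in steps of one. It is at most $\kappa$ at $-\infty$ and at least $\kappa$ at $+\infty$. It changes only at rationals of $O(\log n)$ bits, so binary search finds a direction at which it equals $\kappa$. Each step uses another binary search for the height of the line. This takes $O(\log^2n)$ counting queries per column, or $O(Kr_u)$ time.

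\head{Updates.}
A new point goes to the pool if it is above the ceiling of its column, and to the child of the column otherwise. When $c$ new points of either kind have arrived in a column since its creation, we \emph{close} the column by cutting it by $-\infty$.

A deleted point is removed from the place that stores it, and from the copy of the core. If it was the last witness on one side of some $u$, we compute a new certificate for $u$.

The epoch ends when the pool has received $M/j$ insertions. We then collect all points above the ceilings, delete them from their clumps, and discard the pool. Each closed column is replaced by as few new columns as possible with at most $c$ points each; a new column has one clump and an empty child. In any other column with ceiling $-\infty$, the collected points form one clump. In the remaining columns, the collected points above each edge of the ceiling form a clump, whose base line is the line of that edge. Then the next epoch starts.

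A column starts with at most $c$ points and is closed after $c$ arrivals. This gives the bound on the core and respects the capacity of the child.

\begin{property}
All points of a child belong to the core, and the family of clumps is separated.
\end{property}
\begin{proof}
The first statement is immediate. Every clump lies in one column, so it suffices to compare clumps of the same column. Each clump either lies in the core or was produced by a cut of the current epoch. After a cut by $\lambda$, no clump of the core has a point above $\lambda$; if $\lambda=-\infty$, these clumps are empty. The new clump came from the core, so it has no point above the earlier cutting lines of the epoch. At the end of the epoch, the clumps produced by its cuts are emptied. The new clumps are separated from each other by vertical lines, and from the surviving clumps of their column by their base lines. Deletions preserve separation.
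\end{proof}

\head{Search Procedure.}
Given $s$, we descend the binary tree. If the certificate of $u$ points to one side, we follow it. Otherwise we go right if $s$ is at least the direction of $\lambda_u$, and left if not. We query the child of the column that we reach, the pool, and the family of clumps, and return the best answer.

To prove correctness, suppose that the extreme point $q$ is stored in a child. Then $q$ is a core point, so it is not on a side that was cut by $-\infty$. Suppose that we go right at $u$ while $q$ is on the left. Some undeleted witness on the right is above $\lambda_u$, and $q$ is not. This witness beats $q$ at the direction of $\lambda_u$ and has a larger $x$-coordinate, so it beats $q$ at $s$, a contradiction. The other case is symmetric. Hence we reach the column of $q$.

The query time satisfies $Q(\mu)\le Q(\mu')+Q(\mu'')+O(h\mu)$ with $\mu'\le(1-1/h)\mu$ and $\mu''\le2C\mu/h$. Define $\eta$ by $h^{\eta}=8C^2$, so that $\eta=O(1/\sqrt\ell)$. Then
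\[
(1-1/h)^{1+\eta}+(2C/h)^{1+\eta}\le1-1/(2h),
\]
and induction gives $Q(\mu)=O(h^2\mu^{1+\eta})$. For $\mu=O(\log n)$ this is $\tO(\log n)$.

\head{Update Time and Space Usage.}
Consider a node that receives $I$ insertions, and hence at most $I$ deletions. We bound its cost without the recursive calls. Its columns, cuts, and clumps are determined by the sequence of updates alone. So the independence needed in Lemmas~\ref{lem:del} and~\ref{lem:clumps} holds.

A closed column with $m\ge c$ arrivals has at most $2m$ points and is replaced by $O(m/c)$ columns. Thus at most $I/c$ columns are closed, and $O(I/c)$ columns are created after the first one.

Let $W$ be the sum of $r_u$ over all certificates ever computed. There are at most $j+1$ epochs, so their initial certificates contribute $O(j(I/c)\log n)=O(I/K)$. A certificate is renewed only after $Kr_u$ of its witnesses have been deleted. Witnesses leave the core for the rest of the epoch, so a deleted point is a witness of at most one current certificate. Renewals therefore contribute at most $I/K$, and $W=O(I/K)$.

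It follows that there are at most $W+I/c=O(I/K)$ cuts, and that they move at most $2KW+2I=O(I)$ points. Finding the lines and reporting these points takes $O(I)$ time. The ends of epochs move only pool points and points that were cut. They create at most one clump per cut and one per new column. Altogether, $O(I/K)$ clumps with $O(I)$ points are added, and the cores undergo $O(I)$ updates. Since $K\ge j^4$, Lemmas~\ref{lem:range} and~\ref{lem:clumps} bound the expected cost of the node by $\tO(I)$.

Each insertion into a node causes exactly one recursive insertion, and no other step causes any. So the values $I$ at any one depth of the recursion sum to at most the number of insertions into the root. The depth is $O(h\ell)=\tO(1)$. We give the root a capacity in $[2n,4n)$, and when it is exhausted we insert the current points into a new root. The space is bounded by the time spent since then. We have proved the following.

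\begin{theorem}\label{th:hull}
A set of at most $n$ points in the plane can be maintained under insertions and deletions in $2^{O(\sqrt{\log\log n})}$ expected amortized time, so that an extreme point in any query direction is found in $2^{O(\sqrt{\log\log n})}\log n$ worst-case time. The answers are always correct, and the expected space is $n\,2^{O(\sqrt{\log\log n})}$.
\end{theorem}

\section{Prefix Maximum Queries}
The query $\qtop(a)$ returns the highest point with $x\ge a$, and $\qright(b)$ returns the rightmost point with $y\ge b$. Up to reflection, both are prefix maximum queries, and either decides whether $[a,\infty)\times[b,\infty)$ is empty. We make all coordinates distinct by appending identifiers. In this section $O^*(\cdot)$ hides a factor $\ell^{O(1)}$.

\begin{theorem}\label{th:prefix}
A set of at most $M\le n^{O(1)}$ points can be maintained deterministically in $(\log\log n)^{O(1)}$ amortized time per update and $(\log\log n)^{O(1)}$ words per point, so that $\qtop$ and $\qright$ take $O(1+\log M/\log\log n)$ worst-case time.
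\end{theorem}

\head{Data Structure.}
A node of capacity $M=2^\mu$ now holds at most $M$ points at any time. Empty nodes are not allocated.

If $\mu\le\ell^5$, the node is a \emph{leaf}, implemented as a B-tree on $x$ with degrees between $g$ and $4g$, where $g=\lceil\log^{1/4}n\rceil$. Each B-tree vertex keeps its separators and the highest points of its subtrees in dynamic fusion nodes, which support rank, select, and updates on $\log^{O(1)}n$ keys in constant time~\cite{PT14}. One more word lists the $y$-ranks of these highest points from left to right. A table look-up on this word gives the highest subtree in a suffix, or the last subtree whose rank exceeds a given value, or the new word after one rank has changed. Splits and merges cost $O(g)$ and occur $O(1/g)$ times per update, amortized. So a leaf supports queries, and amortized updates, in $O(1+\mu/\ell)$ time.

For an inner node let $\alpha=\lceil\mu/\ell\rceil$, $\beta=\lceil\alpha/\ell\rceil$, $c=2^\alpha$, and $k=2^\beta$. The points are divided into columns of between $c/8$ and $c$ points; if there is only one column, it may be smaller. Each column is divided by height into an upper part, the \emph{head}, and a lower part, the \emph{tail}. A nonempty column always has a nonempty head. In a newly built column the head consists of the $k$ highest points, or of all points if there are fewer.

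All heads are stored together in the \emph{pool}, a node of capacity $16Mk/c=2^{\mu'}$. Each tail is stored in a node of capacity $c$ \emph{with the axes exchanged}. If that node is not a leaf, its columns are horizontal strips of at most $k$ points. Dictionaries hold the column boundaries, and each head and tail in order of height.

Since $\mu'=\mu-\alpha+\beta+4$ and $\mu>\ell^5$,
\begin{equation}\label{eq:mu}
\mu'+\alpha\le(1+2/\ell^2)\mu,\qquad \max(\mu',\alpha)\le(1-1/(2\ell))\mu .
\end{equation}
The recursion therefore has depth $d=O(\ell^2)$. A point belongs to the nodes of one root-to-leaf path, so a node with $z$ points is built in $O^*(z)$ time and space.

\head{Search Procedure.}
The pool contains the highest point of every column. Hence $\qtop(a)$ is the better of the answers from the pool and from the tail of the column containing $a$. For $\qright(b)$ we first query the pool. If it returns nothing, there is no answer. Otherwise it identifies the rightmost column that has a point with $y\ge b$, and we also query the tail of that column. Inside a tail the two kinds of queries exchange roles.

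By~\eqref{eq:mu}, the values $\mu$ of the visited nodes at any one depth sum to at most $(1+2/\ell^2)^d\log M=O(\log M)$. The same bound holds for the set of all visited leaves. We thus visit $O(d\log M/\ell^5)$ inner nodes, at a cost of $O(\ell^2)$ each, and at most one more leaf than inner nodes. The total time is $O(1+\log M/\ell)$.

\head{Batched Updates.}
The operation $\repl(J,P)$ replaces all points of a node with $x\in J$ by a set $P$ of points with $x\in J$, where $J$ is an interval.

\begin{property}\label{prop:replace}
If $\repl$ removes and adds $z$ points in total, it takes $O^*(z+c)$ amortized time in an inner node and $O^*(z+1)$ in a leaf.
\end{property}
\begin{proof}
In a leaf we update the points one by one. In an inner node we collect the points of all columns that meet $J$ and apply the change. If fewer than $c/4$ points remain, we add up to two neighboring columns. From the collected points we build new columns of between $c/4$ and $c/2$ points, or a single column if the node has fewer than $c/4$ points. Finally, one call of $\repl$ on the pool exchanges the old heads for the new ones. At most $z+O(c)$ points are removed and added in that call. Column sizes do not grow along the chain of pools, so each of the at most $d+1$ calls handles $O(z+dc)$ points.
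\end{proof}
In particular, we can remove the $z$ highest points of a tail, or put $z$ points on top of it, in $O^*(z+k)$ time.

\head{Updates.}
A \emph{single} insertion is passed to the tail of its column if the new point is lower than the highest point of that tail, and to the pool otherwise. A single deletion is passed to the substructure that holds the point. We then apply three rules.

\begin{enumerate}\setlength{\itemsep}{0pt}
\item If a head becomes empty, we remove the $k$ highest points of its tail, or all of them if there are fewer, by $\repl$. They enter the pool by single insertions.
\item If a column reaches $c$ points, or falls to $c/8$ points and is not the only column, we call $\repl$ with its own range and points.
\item After the node has passed $Mk/c$ single insertions to the pool, not counting those of rule~1, we reduce every head with more than $k$ points to its $k$ highest. The surplus is put on top of the tail by $\repl$, and the pool is built anew.
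\end{enumerate}

There are at most $9M/c$ columns, and the total surplus of the heads is at most $Mk/c$. So the pool holds at most $10Mk/c$ points. By Property~\ref{prop:replace}, rule~3 costs $O^*(Mk/c)$, which we charge to the insertions that triggered it. Rule~2 costs $O^*(c)$ and follows $\Omega(c)$ single updates of the column. Rule~1 does nothing if the tail is empty. Otherwise the head had $k$ points when it was last built, refilled, or reduced, and has since undergone at least $k$ single deletions. We charge to them the $O^*(k)$ time and the at most $k$ new insertions.

Thus a single update costs $O^*(1)$ amortized time in its node. A single insertion causes one single insertion at the next depth. A single deletion causes one single deletion and, amortized, at most one single insertion there. Hence $N$ updates at the root cause at most $(i+1)N$ single updates at depth $i$, and $O(d^2N)$ in total. This proves Theorem~\ref{th:prefix}.

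\section{Applications}
\head{Stabbing-Max Data Structure.}
We split each interval into a few one-sided pieces.

\begin{theorem}\label{th:stab}
For any power of two $f$ with $2\le f\le\log n$, stabbing-max queries on $n$ intervals can be answered deterministically in $O(\log n/\log f)$ worst-case time, with $f^2(\log\log n)^{O(1)}$ amortized update time and as many words per interval. In particular, we obtain $O(\log n/\log\log n)$ query time with $O(\log^\eps n)$ update time, and $O(\log n)$ query time with $(\log\log n)^{O(1)}$ update time.
\end{theorem}
\begin{proof}
Since coordinates are integers, we may assume that the intervals are open. Pad the coordinates to $L=b_0f^i=\Theta(\log n)$ bits, where $\ell^3\le b_0\le f\ell^3$. We define a structure for $b$-bit coordinates recursively.

For $b=b_0$ we use a segment tree of degree $f$, allocated on demand. Each vertex keeps a dictionary of priorities and their maximum. Queries take $O(b_0/\log f)$ time and updates $O(fb_0\ell^2)$ time.

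For $b>b_0$, write each coordinate as $f$ digits of $b/f$ bits and consider the trie of these digit strings. An interval is a disjoint union of $O(f)$ ranges of children of trie vertices. The range at the vertex where the paths to its endpoints diverge is stored in a recursive structure for $(b/f)$-bit coordinates at that vertex. Every other range is a prefix or a suffix of the children. For each of these two kinds, a vertex keeps a dictionary of priorities per endpoint, and stores the maxima of these dictionaries by Theorem~\ref{th:prefix} with $M=2^{b/f}$. Nonempty trie vertices are found with a dictionary.

An update makes one recursive call and spends $f\ell^{O(1)}$ further time. A query visits $f$ trie vertices. Since $b/f\ge\ell^3$, its time satisfies
\[
Q(b)\le f\cdot\bigl(Q(b/f)+O(\ell^2+b/(f\ell))\bigr)=f\,Q(b/f)+O(b/\ell).
\]
The recursion has depth $O(\ell/\log f)$, so $Q(L)=O(L/\log f)$. The two special cases are $f=\Theta(\log^{\eps/3}n)$ and $f=2$.
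\end{proof}

\head{Catalogs on a Tree.}
As in~\cite{N10}, let each node $v$ of a fixed tree of size at most $n$ hold a dynamic catalog $C(v)$. Represent $e\in C(v)$ by the interval of pre-order numbers of the subtree of $v$, with priority $e$. The largest element in the catalogs on a node-to-root path is then the answer to a stabbing-max query. So the bounds of Theorem~\ref{th:stab} apply, whatever the length of the path and the degrees of the tree.

\head{Envelopes of Lines.}
The highest of the lines $y=ax+b$ at $x=s$ corresponds to the point $(a,b)$ that is extreme at direction $s$. Hence Theorem~\ref{th:hull} also maintains the upper or lower envelope of a dynamic set of lines, with $\log^{o(1)}n$ time per update and $\log^{1+o(1)}n$ time per evaluation.

\end{document}
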